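\documentclass{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title[Spherical bound states of Schr\"odinger-Newton systems]{Classification of spherical bound states of Schr\"odinger-Newton systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q55, 35Q40, 35Q83, 34L15}
\keywords{Schr\"odinger-Newton equations, excited states, uniqueness, displacement convexity, Vlasov-Poisson system}

\begin{abstract}
We classify the spherically symmetric bound states of Schr\"odinger-Newton systems in two and three dimensions. Each admissible choice of occupation numbers, for finitely or infinitely many orbitals with arbitrary angular momenta and numbers of nodes, determines exactly one solution. The reason is that every radial eigenvalue of a Newtonian potential is convex under displacement of the mass shells. This convexity also gives a sharp logarithmic inequality for each excited level, and existence and uniqueness of the spherical Vlasov-Poisson steady state with a prescribed distribution of actions.
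\end{abstract}
\maketitle

\section{Introduction}
We study the system
\begin{equation}\label{SN}
 i\partial_t\psi_j+\Delta\psi_j-V\psi_j=0,\qquad V=G(|x|)*\sum_j|\psi_j|^2
\end{equation}
in dimension $d=2$ or $d=3$, where
\begin{equation*}
 G(r)=\ln r\quad(d=2),\qquad G(r)=-1/r\quad(d=3).
\end{equation*}
The number of components may be finite or infinite. Our subject is the solutions built from orbitals
\begin{equation}\label{orbitals}
 \phi_{\ell,n}(|x|)\,Y_\ell(x/|x|)\,e^{-i\omega_{\ell,n}t},
\end{equation}
where $Y_\ell$ is a spherical harmonic of degree $\ell$, the profile $\phi_{\ell,n}$ has $n$ nodes, and the total density is spherically symmetric. The mass $m_{\ell,n}$ carried by the level $(\ell,n)$ is its occupation number. With one orbital these are the ground states and excited states of the Choquard-Pekar equation. With several they are the multi-state and multi-$\ell$ boson stars of the physics literature \cite{UB10,CNS26} and the closed-shell states of gravitating fermions in the Hartree approximation.

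For one orbital in three dimensions, Lieb \cite{L77} proved that the ground state is unique and Lions \cite{L80} found infinitely many radial solutions. The family of excited states, indexed by the number of nodes, was computed in \cite{MPT98} and constructed in \cite{TM99}. In the plane, positive solutions were treated in \cite{CSV08}, and Stubbe \cite{S08} proved existence and uniqueness of the nodeless state for every $\ell$. Uniqueness of positive solutions has recently been extended to general Choquard equations \cite{FLZ26,M26}, and for the local power nonlinearity Tang \cite{T26} has proved uniqueness for each number of nodes. For the system \eqref{SN} in three dimensions, Ch\'avez Nambo and Sarbach \cite{CNS26} construct energy minimizers with one nodeless orbital for each of finitely many $\ell$. The published uniqueness theorems for \eqref{SN} that we know of concern a single positive orbital. Beyond that case there are two obstacles: orbitals with nodes are in general saddle points of the energy, and several orbitals do not reduce to a shooting problem with one parameter.

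We show here that the occupation numbers classify all spherical bound states. For every choice of the $m_{\ell,n}\ge0$ with finite positive sum, subject in the plane to a necessary logarithmic moment condition, there is exactly one solution (theorems \ref{existence} and \ref{uniqueness}). No smallness is required, and no ordering: high levels may be filled while lower ones are empty. In three dimensions the frequencies of the occupied levels also determine the potential (theorem \ref{frequencies}). Each solution, however highly excited, is the unique minimizer of a functional of the mass distribution. In the plane this extends the sharp inequality of \cite{S08} to all excited levels (theorem \ref{HLS}).

Everything rests on a convexity inequality for radial eigenvalues (theorem \ref{convexity}). It is modelled on the inequality of Brascamp and Lieb \cite{BL76} for the lowest eigenvalue, and we borrow from \cite{K83,C05} the device of matching points at which two eigenfunctions have the same logarithmic derivative. The interpolation of mass distributions is McCann's \cite{MC97}, carried out in the coordinate $G(r)$. What is new is that in this coordinate the potential energy is linear while all radial eigenvalues are convex. For general domains, higher eigenvalues obey no Brunn-Minkowski inequality \cite{LN26}.

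The last section treats the classical counterpart of \eqref{SN}. Spherical galaxy models are commonly specified by a distribution function of the actions, the potential being found by numerical iteration \cite{PBNC15,WE15}. We prove that this problem has exactly one solution (theorem \ref{classical}). A related functional of the potential was used in \cite{LMR11} to show that steady states decreasing in the energy are local minimizers. Our result is global and needs no monotonicity. We make no claim about non-spherical states or about dynamical stability.

\section{Mathematical Framework}

\subsection{Functional setting}
A spherical mass distribution is described by a measure $\mu$ on $(0,\infty)$. Let $\cM$ be the set of such measures with total mass $M>0$ and $\int|G|\,d\mu<\infty$, and put $F_\mu(r)=\mu((0,r])$. By Newton's theorem the potential and the potential energy of $\mu$ are
\begin{equation*}
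 V_\mu(r)=\int G(\max(r,a))\,d\mu(a),\qquad W(\mu)=\frac12\int V_\mu\,d\mu,
\end{equation*}
and $V_\mu'=F_\mu G'$. For $0<q<M$ let $a(q)=\inf\{r:F_\mu(r)\ge q\}$. We call $y(q)=G(a(q))$ the \emph{shell function} of $\mu$. It is nondecreasing and integrable, and
\begin{equation}\label{shell}
 V_\mu(r)=\int_0^M\max(G(r),y(q))\,dq,\qquad W(\mu)=\int_0^M q\,y(q)\,dq.
\end{equation}
Thus $W$ is linear in $y$, and the sup norm of the difference of two potentials is at most the $L^1$ distance of their shell functions.

A potential $V$ is \emph{admissible} if $V'=FG'$ with $F$ nondecreasing, $0\le F\le M$ and $F\not\equiv0$, and if in addition $V(\infty)=0$ when $d=3$. Then $V=v\circ G$ with $v$ convex and nondecreasing. We call $V$ \emph{regular} if it is also bounded near the origin. Every $V_\mu$ with $\mu\in\cM$ is regular.

\subsection{Levels and bound states}
For admissible $V$, the part of $-\Delta+V$ with angular momentum $\ell\ge0$ is unitarily equivalent to the Friedrichs realization on $L^2(0,\infty)$ of
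\begin{equation*}
 -\frac{d^2}{dr^2}+\frac{\Lambda}{r^2}+V,\qquad \Lambda=\nu(\nu-1),\quad \nu=\ell+\frac{d-1}2 .
\end{equation*}
It has simple eigenvalues $E_{\ell,0}(V)<E_{\ell,1}(V)<\dots$, and the normalized eigenfunction $u_{\ell,n}$ has $n$ zeros. For a level $\alpha=(\ell,n)$ we write
\begin{equation*}
 P_\alpha(V)=u_\alpha^2\,dr,\qquad N_\alpha=1+\ell+n,
\end{equation*}
and we set $G_-=\max(-G,0)$.

\begin{lem}\label{levels}
Let $V,\tilde V,V_k$ be admissible.

(a) If $\varepsilon=\|\tilde V-V\|_\infty$, then $|E_\alpha(\tilde V)-E_\alpha(V)|\le\varepsilon$ and
\begin{equation*}
 E_\alpha(\tilde V)-E_\alpha(V)=\int(\tilde V-V)\,dP_\alpha(V)+o(\varepsilon)\qquad(\varepsilon\to0).
\end{equation*}

(b) If $V_k'\to V'$ almost everywhere, then $P_\alpha(V_k)\to P_\alpha(V)$ weakly.

(c) For all $r>0$ we have $\int V\,dP_\alpha(V)\le E_\alpha(V)\le V(r)+CN_\alpha^2r^{-2}$, with an absolute constant $C$. If $d=3$, then $E_\alpha(V)<0$.

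(d) We have $\int G_-\,dP_\alpha(V)\le b_\alpha$, with $b_\alpha$ independent of $V$. If $d=3$, then $\int r^{-2}\,dP_\alpha(V)$ is also bounded independently of $V$.

The constant $b_\alpha$ can be chosen to depend only on $M$.
\end{lem}
\begin{proof}
Part (a) is the min-max principle and first order perturbation theory for a simple eigenvalue.

In (b), normalize $V_k(1)=V(1)=0$ if $d=2$. Then $V_k\to V$ locally uniformly and $V_k\ge-MG_-$. At infinity $V_k\ge c\ln r-C$ if $d=2$, and $|V_k|\le M/r$ if $d=3$, uniformly for large $k$. Hence the operators converge in the norm resolvent sense, and the eigenfunctions converge.

The upper bound in (c) follows from the min-max principle with trial functions supported in $(r/2,r)$.

Let $T=E_\alpha-\int V\,dP_\alpha$ be the kinetic energy. The virial theorem gives $2T=\int rV'\,dP_\alpha$. If $d=2$ this yields $T\le M/2$. If $d=3$, then $-M/r\le V\le-rV'$, so that $-M^2/4\le E_\alpha\le-T<0$. Now (d) follows from $G_-\le1/r$ and $\int r^{-1}dP_\alpha\le2\sqrt T$, together with Hardy's inequality when $d=3$.
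\end{proof}

We regard the occupation numbers as a measure $m=\sum m_\alpha\delta_\alpha$ of total mass $M$, and define for $\mu\in\cM$
\begin{equation}\label{functional}
 \rho(\mu)=\int P_\alpha(V_\mu)\,dm(\alpha),\qquad
 \cF(\mu)=\int E_\alpha(V_\mu)\,dm(\alpha)-W(\mu).
\end{equation}
A \emph{bound state} with occupation numbers $m$ is a measure $\mu\in\cM$ with $\rho(\mu)=\mu$. It gives the solution \eqref{orbitals} of \eqref{SN} with $\phi_\alpha$ proportional to $r^{(1-d)/2}u_\alpha$ and $\omega_\alpha=E_\alpha(V_\mu)$. Here $m_\alpha$ is shared equally among a basis of spherical harmonics of degree $\ell$; in the plane one may also use $e^{\pm i\ell\vartheta}$ alone. The energy of this solution is $\cF(\mu)$.

In the plane we assume
\begin{equation}\label{moment}
 \int\ln(1+N_\alpha)\,dm(\alpha)<\infty .
\end{equation}
This condition is necessary. Indeed $V_\mu\ge M\ln r\ge M(\ln N_\alpha+1-N_\alpha/r)$, so comparison with the planar hydrogen atom gives $E_\alpha(V_\mu)\ge M\ln N_\alpha+M-M^2$. On the other hand a bound state has $\int E_\alpha\,dm\le M^2/2+2W(\mu)<\infty$.

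In both dimensions $\cF$ is finite on $\cM$ by lemma \ref{levels}(c), and Lipschitz with respect to $y\in L^1$ by lemma \ref{levels}(a). Let $\mu,\sigma\in\cM$ and $h=V_\sigma-V_\mu$. Lemma \ref{levels}(a), dominated convergence and an integration by parts give
\begin{equation}\label{variation}
\begin{split}
 \frac{d}{d\varepsilon}\cF\big((1-\varepsilon)\mu+\varepsilon\sigma\big)\Big|_{\varepsilon=0+}
 &=\int h\,d(\rho(\mu)-\mu)\\
 &=-\int_0^\infty(F_\sigma-F_\mu)(F_{\rho(\mu)}-F_\mu)\,G'\,dr .
\end{split}
\end{equation}

\subsection{Scaling properties}
Let $\mu$ be a bound state and $\kappa>0$. Dividing all radii by $\kappa$ and multiplying all masses by $\kappa^{4-d}$ gives a bound state with frequencies
\begin{equation}\label{scaling}
 \kappa^2(\omega_\alpha-M\ln\kappa)\quad(d=2),\qquad \kappa^2\omega_\alpha\quad(d=3).
\end{equation}
In four dimensions the same operation would preserve the occupation numbers, so theorem \ref{uniqueness} cannot extend to $d=4$.

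\section{A convexity inequality for radial eigenvalues}

\begin{thm}\label{convexity}
Let $V_0=v_0\circ G$, $V_1=v_1\circ G$ and $V=v\circ G$ be regular, and let $0<t<1$. Suppose that for all $g_0,g_1$ in the range of $G$
\begin{equation}\label{hyp}
 v\big((1-t)g_0+tg_1\big)\le(1-t)v_0(g_0)+t\,v_1(g_1).
\end{equation}
Then for every level $\alpha=(\ell,n)$
\begin{equation}\label{conv}
 E_\alpha(V)\le(1-t)E_\alpha(V_0)+tE_\alpha(V_1),
\end{equation}
and equality implies $P_\alpha(V_0)=P_\alpha(V_1)$.
\end{thm}
\begin{proof}
Write $E_i=E_\alpha(V_i)$, $E=(1-t)E_0+tE_1$, $U_i=\Lambda r^{-2}+V_i$ and $U=\Lambda r^{-2}+V$. In steps 1 to 4 we assume $(d,\ell)\ne(2,0)$, so that $\Lambda\ge0$ and $\nu\ge1$.

\emph{Step 1: the Pr\"ufer angle is increasing.} Let $u_i$ be the eigenfunction belonging to $E_i$. Near the origin $u_i\sim cr^\nu$ and $ru_i'/u_i\to\nu$. Put
\begin{equation*}
 B=u_i'^2+(E_i-U_i)u_i^2,\qquad\text{so that}\quad B'=-U_i'u_i^2 .
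\end{equation*}
The function $r^3U_i'=r^{4-d}F_i-2\Lambda$ is nondecreasing and eventually positive. Hence $B$ is first nondecreasing and then nonincreasing, and it decreases strictly for large $r$. It is positive near the origin, and it tends to zero at infinity because it is integrable there. Therefore $B>0$ on $(0,\infty)$.

Define the continuous angle $\theta_i$ by $\cot\theta_i=u_i'/u_i$ and $\theta_i(0+)=0$. Then
\begin{equation*}
 \theta_i'=\cos^2\theta_i+(E_i-U_i)\sin^2\theta_i=\frac{B}{u_i^2+u_i'^2}>0 .
\end{equation*}
Beyond the last node $\zeta=u_i'/u_i$ decreases, and its limit is negative since $u_i\in L^2$. The equation $\zeta'=U_i-E_i-\zeta^2$ shows that the limit is $-\infty$ if $d=2$ and $-\sqrt{|E_i|}$ if $d=3$. So $\theta_i$ maps $(0,\infty)$ onto an interval $(0,\Theta_i)$, where $\Theta_i=(n+1)\pi$ if $d=2$, while for $d=3$
\begin{equation*}
 (n+\tfrac12)\pi<\Theta_i<(n+1)\pi,\qquad \cot^2\Theta_i=|E_i| .
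\end{equation*}

\emph{Step 2: interpolation at equal angles.} Let $r_i(\theta)$ be the inverse of $\theta_i$, and let $g_i(\theta)=G(r_i(\theta))$. Then $r_i^{-2}=k(g_i)$ and $1/r_i'=K(g_i,g_i')$, where
\begin{equation}\label{kK}
\begin{aligned}
 k(g)&=e^{-2g},& K(g,p)&=e^{-g}/p&&(d=2),\\
 k(g)&=g^2,& K(g,p)&=g^2/p&&(d=3).
\end{aligned}
\end{equation}
The function $k$ is strictly convex. The function $K$ is jointly convex for $p>0$, and strictly so if $d=2$. The equation for the angle says that equality holds in
\begin{equation}\label{angle}
 K(g_i,g_i')+\big(\Lambda k(g_i)+v_i(g_i)\big)\sin^2\theta\le\cos^2\theta+E_i\sin^2\theta .
\end{equation}

Let $\Theta=\max(\Theta_0,\Theta_1)$. If $\Theta_i<\Theta$, which happens only for $d=3$, extend $g_i$ by zero to $[\Theta_i,\Theta)$ and set $K(0,0)=v_i(0)=0$. Then $K$ remains convex, being homogeneous of degree one, and \eqref{hyp} remains true by continuity. Inequality \eqref{angle} also persists, because $\cot^2\theta\ge|E_i|$ on the added interval.

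Now put $g=(1-t)g_0+tg_1$ and $r(\theta)=G^{-1}(g(\theta))$. This is an increasing homeomorphism of $(0,\Theta)$ onto $(0,\infty)$, and it is $C^1$ with positive derivative except at one point at most. Its inverse $\theta(r)$ is locally absolutely continuous, with $\theta'=K(g,g')$. Averaging \eqref{angle} and using convexity and \eqref{hyp}, we obtain
\begin{equation}\label{sub}
 \theta'\le\cos^2\theta+(E-U)\sin^2\theta .
\end{equation}

\emph{Step 3: Sturm comparison.} The points where $\theta=\pi,\dots,n\pi$ divide $(0,\infty)$ into $n+1$ open intervals $I_0,\dots,I_n$. On each of them let $w=\exp\int\cot\theta\,dr$. By \eqref{sub},
\begin{equation*}
 \delta:=\frac{w''}{w}-U+E=\frac{\cos^2\theta+(E-U)\sin^2\theta-\theta'}{\sin^2\theta}\ge0 .
\end{equation*}
We examine $w$ at the endpoints. Near a point $c$ with $\theta(c)=j\pi$, inequality \eqref{sub} gives $\theta'\le1+C|\theta-j\pi|$. Hence $|\cot\theta|\ge|r-c|^{-1}-C$ and $w=O(|r-c|)$. Near the origin $r(\theta)$ lies between $r_0(\theta)$ and $r_1(\theta)$, so $r\cot\theta\to\nu\ge1$ and $w=O(r^{3/4})$. At infinity $w$ decays at least exponentially. Consequently each $I_j$ carries compactly supported Lipschitz cutoffs $\chi$, eventually equal to $1$ on any compact subset, with $\int\chi'^2w^2\,dr\to0$.

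Suppose that $E^*=E_\alpha(V)\ge E$, and let $u$ be the corresponding eigenfunction. If $u$ has no zero in $I_j$, two integrations by parts give
\begin{equation*}
 \int_{I_j}u^2\Big[\Big(\frac{\chi w}{u}\Big)'\Big]^2dr+\int_{I_j}(\delta+E^*-E)\chi^2w^2\,dr=\int_{I_j}\chi'^2w^2\,dr .
\end{equation*}
Passing to the limit, we find that $E^*=E$, that $\delta=0$ on $I_j$, and that $u$ is a multiple of $w$ there. In particular $u$ vanishes at those endpoints of $I_j$ which lie in $(0,\infty)$.

Assume that some $I_i$ contains a zero of $u$. Each other interval then either contains a zero or has one at its endpoint facing $I_i$. This produces $n+1$ distinct zeros, which is impossible. So no $I_j$ contains a zero. We have shown that $E^*\ge E$ implies $E^*=E$ and $\delta=0$ almost everywhere. This proves \eqref{conv}.

\emph{Step 4: equality.} If equality holds in \eqref{conv}, then $\delta=0$, so the convexity inequality for $K$ is an equality for almost every $\theta$. For $d=2$ this gives $g_0=g_1$. For $d=3$ it gives $g_0'/g_0=g_1'/g_1$ on the common domain. Then $r_0/r_1$ is constant, and the constant is $1$ because $r_i\cot\theta\to\nu$ as $\theta\to0$. In both cases $\theta_0=\theta_1$, whence $u_0=\pm u_1$.

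\emph{Step 5: the case $d=2$, $\ell=0$.} Here $\Lambda<0$, and we work with $\phi_i=r^{-1/2}u_i$ and the measure $r\,dr$. Define $\theta_i$ by $\cot\theta_i=\phi_i'/\phi_i$ and $\theta_i(0)=\pi/2$. Then
\begin{equation*}
 \theta_i'-r^{-1}\sin\theta_i\cos\theta_i=\cos^2\theta_i+(E_i-V_i)\sin^2\theta_i .
\end{equation*}
By lemma \ref{swave} of the appendix, $\theta_i$ increases from $\pi/2$ to $(n+1)\pi$ with positive derivative, and $g_i'\sin\theta\cos\theta<1/2$. Equality holds in \eqref{angle} if we omit the term containing $\Lambda$ and replace $K$ by
\begin{equation*}
 K_\theta(g,p)=e^{-g}\big(p^{-1}-\sin\theta\cos\theta\big).
\end{equation*}
The Hessian of $K_\theta$ has determinant $e^{-2g}p^{-4}(1-2p\sin\theta\cos\theta)$, and $\partial_p^2K_\theta>0$. So $K_\theta$ is strictly convex on the convex set $\{p>0,\ p\sin\theta\cos\theta<1/2\}$, which contains both points $(g_i,g_i')$.

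Step 2 therefore gives $\delta:=(w''+w'/r)/w-V+E\ge0$. The bounds on $w$ at the nodes and at infinity are unchanged. Near the origin $w$ is bounded, and logarithmic cutoffs give $\int\chi'^2w^2r\,dr\to0$. Steps 3 and 4 now apply with the weight $r$.
\end{proof}

We use the theorem in the following form.

\begin{lem}\label{tangent}
Let $y_0,y_1$ be integrable functions on $(0,M)$. If $d=3$, suppose that they are nonpositive and that neither vanishes almost everywhere. Let $V_0,V_1$ be the potentials given by \eqref{shell}. Then
\begin{equation}\label{tang}
 E_\alpha(V_1)-E_\alpha(V_0)\ge\int_0^M P_\alpha(V_0)\big(\{r:G(r)<y_0(q)\}\big)\,\big(y_1(q)-y_0(q)\big)\,dq,
\end{equation}
and the inequality is strict unless $P_\alpha(V_0)=P_\alpha(V_1)$.
\end{lem}
\begin{proof}
Let $V_t$ be the potential of $y_t=(1-t)y_0+ty_1$. It is regular. Since $\max(g,y)$ is jointly convex in $(g,y)$, hypothesis \eqref{hyp} holds along this segment. By theorem \ref{convexity} the function $e(t)=E_\alpha(V_t)$ is convex, and
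\begin{equation*}
 e(1)-e(0)\ge2\big(e(\tfrac12)-e(0)\big)\ge e'(0+),
\end{equation*}
where the first inequality is strict unless $P_\alpha(V_0)=P_\alpha(V_1)$. Moreover $\|V_t-V_0\|_\infty\le t\|y_1-y_0\|_1$ and
\begin{equation*}
 V_t(r)-V_0(r)\ge t\int_{\{q:\,G(r)<y_0(q)\}}(y_1-y_0)\,dq .
\end{equation*}
By lemma \ref{levels}(a), $e'(0+)$ is at least the right side of \eqref{tang}.
\end{proof}

\section{Bound states}

\subsection{Existence of bound states}
\begin{thm}\label{existence}
Let $m$ be any occupation numbers with $0<M<\infty$, satisfying \eqref{moment} if $d=2$. Then there is a bound state with occupation numbers $m$.
\end{thm}
\begin{proof}
For $R>1$, the measures in $\cM$ supported in $[1/R,R]$ form a weakly compact set on which $\cF$ is continuous. Let $\mu_R$ minimize $\cF$ on this set, and write $F_R,V_R,y_R$ for the associated functions. Let $\sigma$ be obtained from $\rho(\mu_R)$ by moving the mass outside $[1/R,R]$ to the nearest endpoint. The derivative \eqref{variation} in the direction of $\sigma$ equals $-\int(F_\sigma-F_R)^2G'\,dr$, and it is nonnegative. Hence $\sigma=\mu_R$, that is,
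\begin{equation}\label{truncated}
 F_R=F_{\rho(\mu_R)}\quad\text{on }[1/R,R).
\end{equation}
By Helly's theorem, $F_R$ converges almost everywhere to a nondecreasing function $F$ along a sequence $R\to\infty$. We claim that $F\not\equiv0$.

Let $d=2$. We have $V_R\ge V_R(1)-MG_-$ and $V_R(1)=\int\max(y_R,0)\,dq$. By lemma \ref{levels}(c),(d) and \eqref{shell},
\begin{equation*}
 \cF(M\delta_1)\ge\cF(\mu_R)\ge\int_0^M(M-q)\max(y_R,0)\,dq-M\int b_\alpha\,dm .
\end{equation*}
Since $y_R$ is nondecreasing, $y_R(M/2)$ is bounded above, and the claim follows.

Let $d=3$. For a single shell of radius $a$, lemma \ref{levels}(c) gives
\begin{equation*}
 a\,\cF(M\delta_a)\le\int\min\big(0,-M+CN_\alpha^2/a\big)\,dm+\frac{M^2}2,
\end{equation*}
which tends to $-M^2/2$ as $a\to\infty$. So $\limsup\cF(\mu_R)<0$. If $F\equiv0$, then $V_R\to0$ locally uniformly, with $|V_R|\le M/r$. By lemma \ref{levels}(d), the integral $\int V_R\,dP_\alpha(V_R)$ then tends to zero and is at least $-Mb_\alpha$. As $W\le0$, dominated convergence gives $\liminf\cF(\mu_R)\ge0$, a contradiction.

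Thus there is an admissible $V$ with $V'=FG'$. By lemma \ref{levels}(b), $\rho(\mu_R)$ converges weakly to $\mu=\int P_\alpha(V)\,dm$, which has mass $M$. By \eqref{truncated}, $F=F_\mu$.

It remains to check that $\mu\in\cM$. Lemma \ref{levels}(d) gives $\int G_-\,d\mu<\infty$, which suffices if $d=3$. If $d=2$, choose $r_0\ge1$ with $c=F(r_0)>0$. Then
\begin{equation*}
 V(r)\ge V(1)+c\max\big(\ln(r/r_0),0\big)-MG_-(r).
\end{equation*}
Lemma \ref{levels}(c) with $r=1+N_\alpha$ now yields
\begin{equation*}
 \int\max(\ln r,0)\,dP_\alpha(V)\le C\big(1+b_\alpha+\ln(1+N_\alpha)\big),
\end{equation*}
and the right side is $m$-integrable. So $\mu\in\cM$. Since $V-V_\mu$ is constant, $\rho(\mu)=\mu$.
\end{proof}

\subsection{Uniqueness of bound states}
\begin{thm}\label{uniqueness}
The bound state of theorem \ref{existence} is the only one with occupation numbers $m$. It is the unique minimizer of $\cF$ on $\cM$.
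\end{thm}
\begin{proof}
Let $\mu_0$ be a bound state and let $\mu_1\in\cM$ be arbitrary, with shell functions $y_0$ and $y_1$. The measure $\mu_0=\rho(\mu_0)$ has no atoms, so
\begin{equation}\label{key}
 \int P_\alpha(V_{\mu_0})\big(\{G<y_0(q)\}\big)\,dm(\alpha)=\mu_0\big(\{G<y_0(q)\}\big)=q .
\end{equation}
Integrating \eqref{tang} with respect to $m$ and using \eqref{shell}, we obtain
\begin{equation*}
 \int\big(E_\alpha(V_{\mu_1})-E_\alpha(V_{\mu_0})\big)\,dm\ge\int_0^Mq\,(y_1-y_0)\,dq=W(\mu_1)-W(\mu_0).
\end{equation*}
This says that $\cF(\mu_1)\ge\cF(\mu_0)$. Every bound state is therefore a global minimizer.

Suppose that $\mu_1$ is also a minimizer. Then \eqref{tang} is an equality for $m$-almost every $\alpha$, so $\rho(\mu_1)=\rho(\mu_0)=\mu_0$. The derivative \eqref{variation} at $\mu_1$ in the direction of $\mu_0$ equals $-\int(F_{\mu_0}-F_{\mu_1})^2G'\,dr$. It must be nonnegative, and hence $\mu_1=\mu_0$.
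\end{proof}

\subsection{Dependence on parameters and admissible frequencies}
One may prescribe the frequencies instead of the masses.

\begin{thm}\label{frequencies}
Suppose that two bound states occupy the same levels with the same frequencies. If $d=2$, suppose also that they have the same total mass. Then they have the same potential, and hence the same density and the same normalized orbitals.
\end{thm}
\begin{proof}
Let the total masses be $M_0\le M_1$. If $M_0<M_1$, then $d=3$, and we extend $y_0$ by zero to $(0,M_1)$. This does not change $V_0$. We apply \eqref{tang} at $y_0$ and integrate against the first set of occupation numbers, and then do the same with the two states exchanged. The left sides vanish, so \eqref{key} gives
\begin{equation*}
 0\ge\int_0^{M_1}\min(q,M_0)(y_1-y_0)\,dq,\qquad 0\ge\int_0^{M_1}q\,(y_0-y_1)\,dq .
\end{equation*}
The right sides add up to $\int_{M_0}^{M_1}(q-M_0)(-y_1)\,dq\ge0$. So both inequalities are equalities. By lemma \ref{tangent} the occupied orbitals of the two states coincide, and the eigenvalue equation gives $V_0=V_1$.
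\end{proof}

For a single occupied level $\alpha$, theorem \ref{uniqueness} and \eqref{scaling} determine the frequency as a function of the mass. In three dimensions $\omega$ is a negative multiple of $M^2$, so there is exactly one state for each $\omega<0$. In the plane there is a constant $M_\alpha>0$ such that
\begin{equation}\label{omega}
 \omega=-\frac M2\ln\frac M{M_\alpha}.
\end{equation}
Put $\omega_\alpha^*=M_\alpha/(2e)$. Up to a phase, the planar equation with one component thus has one solution $\phi(r)e^{i\ell\vartheta-i\omega t}$ with $n$ nodes if $\omega\le0$ or $\omega=\omega_\alpha^*$. It has two if $0<\omega<\omega^*_\alpha$, and none if $\omega>\omega_\alpha^*$. The alternative found in \cite{S08} for the ground state therefore holds at every level.

\section{A logarithmic Hardy-Littlewood-Sobolev inequality for excited levels}
The minimizing property in theorem \ref{uniqueness} is a sharp lower bound for weighted sums of eigenvalues. We state it explicitly for a single level in the plane.

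\begin{thm}\label{HLS}
Let $f\ge0$ be a radial function on $\Real^2$ with $\int f=1$ and $\int|\ln|x||\,f<\infty$. For every level $\alpha$ and every $\lambda>0$,
\begin{equation}\label{logHLS}
 E_\alpha\big(\lambda\ln|\cdot|*f\big)\ge\frac\lambda2\iint\ln|x-x'|\,f(x)f(x')\,dx\,dx'+\frac\lambda8\Big(1-2\ln\frac\lambda{M_\alpha}\Big).
\end{equation}
Equality holds if and only if $\lambda f$ is the density of the bound state with occupation numbers $\lambda\delta_\alpha$.
\end{thm}
\begin{proof}
Let $\mu$ be that bound state and $\omega$ its frequency. By the virial theorem its normalized orbital has kinetic energy $\frac1{2\lambda}\int F_\mu\,d\mu=\lambda/4$. Hence $\omega=\lambda/4+2W(\mu)/\lambda$, and by \eqref{omega}
\begin{equation*}
 \cF(\mu)=\lambda\omega-W(\mu)=\frac{\lambda^2}8\Big(1-2\ln\frac\lambda{M_\alpha}\Big).
\end{equation*}
Now apply theorem \ref{uniqueness} to the mass distribution $\lambda f$ and divide by $\lambda$.
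\end{proof}

For $\ell=n=0$, take $f=|u|^2$, use $u$ as a trial function on the left of \eqref{logHLS}, and optimize over $\lambda$. This returns the inequality of \cite{S08} for radial $u$.

\section{Classical steady states}
We turn to the gravitational Vlasov-Poisson system
\begin{equation*}
 \partial_tf+2p\cdot\nabla_xf-\nabla V\cdot\nabla_pf=0,\qquad V=G(|x|)*\int f\,dp,
\end{equation*}
again for $d=2,3$. In an admissible potential, an orbit with angular momentum $L>0$ and energy $E$ has radial action
\begin{equation*}
 J=\frac1\pi\int_{\{w>0\}}\sqrt{w}\,dr,\qquad w=E-V-\frac{L^2}{r^2}.
\end{equation*}
The function $w$ is concave in the variable $G(r)$. So $\{w>0\}$ is an interval, and $w$ vanishes to first order at its endpoints. The action increases continuously from $0$ to $\infty$ over the range of bound energies. For $\alpha=(L,J)\in(0,\infty)^2$ we can therefore define $E_\alpha(V)$ as the energy with action $J$. Let $P_\alpha(V)$ be the probability measure proportional to $w^{-1/2}dr$ on $\{w>0\}$, which records the time spent at each radius, and put $N_\alpha=L+J$.

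A distribution function $f(L,J)$ induces a measure $m$ on $(0,\infty)^2$ that does not depend on the potential. For example, $dm=16\pi^3Lf\,dL\,dJ$ if $d=3$. The function $f$ is a self-consistent steady state in the potential $V_\mu$ exactly when $\rho(\mu)=\mu$, with $\rho$ as in \eqref{functional}.

\begin{thm}\label{classical}
Let $m$ be a measure on $(0,\infty)^2$ with total mass $0<M<\infty$. Assume
\begin{equation*}
 \int\ln\Big(1+L+J+\frac1L\Big)\,dm<\infty\quad(d=2),\qquad
 \int\frac{dm}{L(L+J)}<\infty\quad(d=3).
\end{equation*}
Then there is exactly one $\mu\in\cM$ with $\rho(\mu)=\mu$, and it is the unique minimizer of $\cF$.
\end{thm}

The hypothesis holds, for instance, for every bounded $f\ge0$ with compact support in $[0,\infty)^2$ and positive mass.

\begin{proof}
The proofs of lemma \ref{tangent} and of theorems \ref{existence} and \ref{uniqueness} use only lemma \ref{levels}(a)--(d), theorem \ref{convexity}, the absence of atoms in $P_\alpha$, and the $m$-integrability of $b_\alpha$ and, for $d=2$, of $\ln(1+N_\alpha)$. We verify these properties for classical orbits.

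The first claim in (a) follows from the monotonicity of the action. If $w$ is changed by a function $h$ with $\|h\|_\infty=O(\varepsilon)$, then $\pi J$ changes by $\frac12\int_{\{w>0\}}h\,w^{-1/2}dr+O(\varepsilon^{3/2})$, since $w$ vanishes to first order at the turning points. Keeping $J$ fixed gives the second claim.

In (b), the potentials converge locally uniformly after normalization, and so do the functions $w_k$. Their concavity in $G$ makes $w_k^{-1/2}$ uniformly integrable, which gives the convergence of $P_\alpha(V_k)$.

The lower bound in (c) is clear. If the upper bound failed with a large constant $C$, the interval $(r/2,r)$ alone would contribute more than $J$ to the action.

For (d), let $T=E_\alpha-\int V\,dP_\alpha\ge L^2\int r^{-2}dP_\alpha$. The virial identity holds for periodic orbits, so $T\le M/2$ if $d=2$, and $T\le-E_\alpha$ if $d=3$. In the latter case, comparison with the Kepler potential $-M/r$ gives $-E_\alpha\le M^2/(4N_\alpha^2)$. By Jensen's inequality we may take
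\begin{equation*}
 b_\alpha=\ln\big(1+\sqrt M/L\big)\quad(d=2),\qquad b_\alpha=\frac{M}{2L(L+J)}\quad(d=3).
\end{equation*}
These functions are $m$-integrable by hypothesis.

Finally we prove theorem \ref{convexity}, with the notation of its proof. Parametrize the orbit in $V_i$ by its partial action $\theta=\int^r\sqrt{w_i}\,dr\in(0,\pi J)$. Then $1/r_i'=\sqrt{w_i}$, that is,
\begin{equation*}
 E_i=K(g_i,g_i')^2+L^2k(g_i)+v_i(g_i),
\end{equation*}
with $k$ and $K$ as in \eqref{kK}. The function $K^2$ is convex, being the square of a positive convex function. So the interpolated curve $r(\theta)$ satisfies
\begin{equation*}
 E-V(r)-\frac{L^2}{r^2}\ge\frac1{r'^2}.
\end{equation*}
The action in $V$ at energy $E$ is therefore at least $\pi^{-1}\int_0^{\pi J}d\theta=J$, which means that $E_\alpha(V)\le E$. Since $k$ is strictly convex, equality forces $r_0=r_1$. Then the two orbits fill the same interval and $w_0=w_1$ on it, so $P_\alpha(V_0)=P_\alpha(V_1)$.
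\end{proof}

\appendix
\section{Planar orbitals without angular momentum}
\begin{lem}\label{swave}
Let $d=2$, let $V$ be regular, and let $\phi$ be a radial eigenfunction of $-\Delta+V$ with eigenvalue $E$. Put $\zeta=\phi'/\phi$. Then
\begin{equation*}
 -\zeta'>\max(0,2\zeta/r)
\end{equation*}
wherever $r>0$ and $\phi\ne0$. Moreover $\zeta\to-\infty$ as $r\to\infty$.
\end{lem}
\begin{proof}
Put $A=-\zeta'$, $s=\ln r$, $\eta=r\zeta$ and $Q=r^2(E-V)$. Then
\begin{equation*}
 \phi_{ss}=-Q\phi,\qquad r^2A=Q+\eta^2+\eta .
\end{equation*}
Wherever $\eta\ge0$ we have $Q>0$. Otherwise $|\phi|$ would be convex and nondecreasing in $s$ from that point on, and could not be square integrable. In particular $A>0$ wherever $\zeta\ge0$.

We show next that $Q>\eta(1-\eta)$ wherever $\eta>0$, which is the inequality $A>2\zeta/r$. Suppose that it fails at some point. Translate $s$ so that this point is $s=0$, and normalize $\phi(0)=1$. With $Q_0=Q(0)$ and $\eta_0=\eta(0)$ we then have
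\begin{equation*}
 0<Q_0<\eta_0<1,\qquad Q_0\le1/4 .
\end{equation*}
Since $V$ is convex and nondecreasing in $s$, there is $\beta\ge0$ with $Q(s)\le Q_0e^{2s}(1-\beta s)$ for all $s$.

Let $s_1>0$ be the first zero of $\phi_s$. On $[0,s_1]$ we have $Q>0$ and $0<\phi\le1+s$. If $\beta\ge3$, then $s_1<1/\beta\le1/3$ and
\begin{equation*}
 \eta_0=\int_0^{s_1}Q\phi\,ds\le Q_0\,e^{2/3}\cdot\frac43\cdot\frac1{2\beta}<Q_0,
\end{equation*}
which is false. So $\beta<3$.

On $(-\infty,0]$ we have $Q>0$, and $\phi_s\to0$ as $s\to-\infty$. As $\eta_0>0$, the function $\phi$ must have a first zero $s_2<0$, and $|\phi|$ decreases on $(-\infty,s_2)$. Integrating the equation twice gives
\begin{equation*}
 1\le\int_{-\infty}^{s_2}(s_2-s)Q\,ds\le Q_0\int_0^\infty\tau e^{-2\tau}(1+\beta\tau)\,d\tau=\frac{Q_0(1+\beta)}4<\frac14,
\end{equation*}
a contradiction.

It remains to prove $A>0$ where $\zeta<0$. With $F=rV'$ and $h=\zeta+rF$, differentiation of the equation gives
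\begin{equation}\label{Aeq}
 (r\phi^2A)'=-r^{-1}\phi^2h .
\end{equation}
The function $A$ is positive near the left end of each nodal interval: it tends to $+\infty$ at a node and to $(E-V(0))/2>0$ at the origin. Suppose that it has a first zero $c$ in such an interval. Then $\zeta(c)<0$. By \eqref{Aeq}, $h$ is positive at points arbitrarily close to $c$ on the left. So $\zeta(c)+cF(c-)\ge0$, and in particular $F(c-)>0$. Since $\zeta'(c)=0$, it follows that $h>0$, and hence $A<0$, immediately to the right of $c$.

As long as $A<0$, the function $h$ increases and $r\phi^2A$ keeps decreasing. Thus $\zeta$ is negative and increasing on the rest of the nodal interval. This is impossible if the interval ends at a node, where $\zeta\to-\infty$. It is also impossible if the interval is unbounded, because $\zeta'=V-E-\zeta^2-\zeta/r$ would tend to $+\infty$ while $\zeta$ stays bounded. Hence $A>0$. The same equation shows that the decreasing function $\zeta$ cannot stay bounded at infinity.
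\end{proof}

\end{document}
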